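\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Positive measure for typical slices]{Positive Hausdorff measure for
typical slices of dynamically defined sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A80 Secondary: 28A78}
\keywords{Self-similar set, slices, Hausdorff measure, packing measure, sums
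of Cantor sets}

\begin{abstract}
Let $1\le m<n$, and let $K\subset\R^n$ be a strongly separated self-similar
set of dimension $s>m$ with finite rotation group. We prove that a typical
slice of $K$ of codimension $m$ has positive and finite $(s-m)$-dimensional
Hausdorff measure, and infinite packing measure. Positivity was known for
$s>2m$. We also consider products $C_a\times C_b$ of central Cantor sets of
dimension greater than $1$. Rapaport showed that their typical slices are
null in the critical dimension for certain Pisot parameters. We show that
for every $b$ and almost every $a$ they have positive measure. Both results
follow from the H\"older continuity of projected densities. In particular,
almost every projection of a planar self-similar set of dimension greater
than $1$ contains an interval, and so does $C_a+C_b$ for almost every pair
with $\dim C_a+\dim C_b>1$.
\end{abstract}

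\maketitle

\section{Introduction}

Fix integers $1\le m<n$ and a compact set $K\subset\R^n$ with
$0<\cH^s(K)<\infty$, where $s>m$. Write $\mu$ for $\cH^s|_K$ normalized to
have mass $1$, and $\xi_G$ for the invariant probability measure on the space
$G$ of linear subspaces of codimension $m$. By the slicing theorem of
Marstrand and Mattila \cite[Chapter 10]{Ma}, for $\mu\times\xi_G$-a.e.
$(x,V)$ the slice $K\cap(x+V)$ has dimension $s-m$ and finite
$\cH^{s-m}$-measure. We are concerned with whether this measure is positive
when $K$ is dynamically defined.

Suppose first that $K$ is self-similar and satisfies the strong separation
condition (SSC). Kempton \cite{Ke} and Rapaport \cite{Ra1} reduced the
question to the boundedness of the densities of the projections of $\mu$.
For a finite rotation group, Rapaport deduced positivity when $m=1$ and $s>2$
\cite[Corollary 2]{Ra1}, and more generally when $s>2m$ (see the introduction
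of \cite{Ra2}). This is the range in which typical projections of
\emph{every} measure of finite $s$-energy have continuous densities
\cite{PS}, and it is empty in the plane. For smaller $s$, Shmerkin and
Solomyak \cite{SS} and Shmerkin \cite{Sh2} obtained $L^q$ densities for
projections of homogeneous planar measures, for all finite $q$ in
\cite{Sh2}. Recent work treats prescribed directions under hypotheses on the
rotations or on the slope \cite{ARW,JS1,JS2,JX}. These results do not give
bounded densities in the whole range $s>m$.

Theorem \ref{T1} below gives H\"older densities in the whole range, and
Theorem \ref{T2} deduces that typical slices have positive Hausdorff measure
and infinite packing measure. The statement on packing measure extends
results of Orponen \cite{Or}, for planar sets without rotations, and of
Rapaport \cite[Corollary 5]{Ra1}, for $m=1$ and $s>2$. It also follows that
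typical projections have interior points. For planar sets Takahashi
\cite{Ta1} obtained interior points after perturbing the set.

Next let $K=C_a\times C_b$ be a product of central Cantor sets, with
$s=\dim K>1$. Building on \cite{NPS}, Rapaport \cite[Theorem 6]{Ra1} proved
that typical slices are $\cH^{s-1}$-null when $1/a$ and $1/b$ are Pisot
numbers and $\log a/\log b$ is irrational. Theorem \ref{T4} shows that this
behaviour is exceptional: for every $b$ and almost every $a$ the measure is
positive, in every direction other than those of the axes. It also shows
that $C_a+C_b$ contains an interval for these parameters, which is the
almost-everywhere form of Palis' conjecture for central Cantor sets.
Solomyak \cite{So} proved that such sums typically have positive length.
Intervals were found by Moreira and Yoccoz \cite{MY} for generic nonlinear
Cantor sets, and by Takahashi \cite{Ta2} for a dense set of self-similar
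pairs. See \cite{ACM} for a recent account.

The idea of both proofs is as follows. Suppose that for many parameters there
is a point at which the projected measure oscillates at a small scale $r$.
We choose such a parameter at random, and magnify the corresponding fibre
around a random point. At the end of this process the fibre must lie in a
small exceptional set. On the other hand, each magnification makes some more
digits of the parameter irrelevant, and we show that their entropy passes to
the position of the fibre.

Several ingredients are borrowed. The magnification of fibres goes back to
Furstenberg \cite{Fu}, and visits of a magnified line to an exceptional set
are also estimated in \cite{JX}. Entropy between two scales is used as in
Hochman \cite{Ho} and Varj\'u \cite{Va}. Arguing at an extremal exponent is
modelled on \cite{Sh2}, and the repeated use of a projection inequality is in
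the spirit of \cite{BH}. The splitting of digits in Section \ref{S4} comes
from \cite{Sh1,SS}.

The results are stated in Section \ref{S2}. Section \ref{S3} deals with
self-similar sets, and Section \ref{S4} with products of Cantor sets.

\section{Statement of the results}\label{S2}

\subsection{Slices of self-similar sets}

Let $\{\varphi_i\}_{i\in\Lambda}$ be a finite family of similarities of
$\R^n$ with attractor $K$. The linear part of $\varphi_i$ is $r_ih_i$, where
$0<r_i<1$ and $h_i\in O(n)$. Let $\Gamma$ be the group generated by the $h_i$.
Recall that $\Gamma$ is \emph{virtually abelian} if it has an abelian subgroup
of finite index. This is so if $\Gamma$ is finite, if all the $h_i$ are equal,
and always if $n=2$. For $V\in G$ write $V_x=x+V$, and let $P_{V^\perp}$ be the
orthogonal projection onto $V^\perp$.

\begin{thm}\label{T1}
Let $\mu=\sum_ip_i\,\varphi_i\mu$ be a self-similar probability measure, with
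all $p_i>0$. Assume that $\Gamma$ is virtually abelian, and that for some $s>m$
and $C>0$ we have $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$. Then there is
$\gamma>0$ such that $P_{V^\perp}\mu$ has a $\gamma$-H\"older density for
$\xi_G$-a.e. $V$.
\end{thm}

The threshold $m$ cannot be lowered, since a single projection with bounded
density forces $\mu(B(x,r))=O(r^m)$.

\begin{thm}\label{T2}
Assume the SSC and $s=\dim_HK>m$, and let $\mu=\cH^s|_K/\cH^s(K)$.

(i) If $\Gamma$ is finite, then $0<\cH^{s-m}(K\cap V_x)<\infty$ for
$\mu\times\xi_G$-a.e. $(x,V)$.

(ii) If $\Gamma$ is virtually abelian, then the packing measure
$\mathcal P^{s-m}(K\cap V_x)$ is infinite for $\mu\times\xi_G$-a.e. $(x,V)$.
\end{thm}

\begin{cor}\label{C3}
If $\Gamma$ is virtually abelian and $\dim_HK>m$, then $P_{V^\perp}K$ has
nonempty interior in $V^\perp$ for $\xi_G$-a.e. $V$. No separation condition
is needed.
\end{cor}

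\begin{rem*}
Part (i) of Theorem \ref{T2} can fail for infinite $\Gamma$, even in the plane
\cite[Corollary 1.3]{Ra2}. We do not know whether Theorem \ref{T1} and part
(ii) hold for every $\Gamma$ when $n\ge3$.
\end{rem*}

\subsection{Slices of self-affine sets}

Now let $n=2$ and $m=1$. For $0<a<\frac12$ let $\mu_a$ be the law of
$(1-a)\sum_{l\ge0}\omega_la^l$, where the $\omega_l$ are independent and
uniform in $\{0,1\}$. Its support is the central Cantor set $C_a$, of
dimension $d_a=\ln2/\ln(1/a)$.

\begin{thm}\label{T4}
Let $0<b<\frac12$. For Lebesgue-a.e. $a\in(0,\frac12)$ with $d_a+d_b>1$ the
following hold.

(i) For every $\lambda\ne0$, the image of $\mu_a\times\mu_b$ under
$(x,y)\mapsto\lambda x+y$ has a H\"older density. The H\"older exponent and
norm are uniform for $\lambda$ in compact subsets of $\R\setminus\{0\}$. In
particular $\lambda C_a+C_b$ contains an interval.

(ii) For every $V\in G$ other than the two coordinate axes,
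\[
0<\cH^{d_a+d_b-1}\big((C_a\times C_b)\cap V_z\big)<\infty
\quad\text{for }\mu_a\times\mu_b\text{-a.e. }z.
\]
\end{thm}

\begin{rem*}
By \cite[Theorem 6]{Ra1} both parts fail for $a=\frac14$ and $b=\frac13$, so
``a.e.'' cannot be replaced by ``every''. We do not identify the exceptional
parameters. If $\log a/\log b$ is rational then $C_a\times C_b$ is
self-similar with trivial $\Gamma$, so typical slices have positive measure by
Theorem \ref{T2}. Thus the irrationality assumption in \cite[Theorem 6]{Ra1}
is necessary.
\end{rem*}

\section{Proof of the results on self-similar sets}\label{S3}

\subsection{Preliminaries}\label{S31}

Fix a smooth radial probability density $\phi$ on $\R^m$, supported in the
unit ball, with $\phi(0)>0$. Set $\phi_r(x)=r^{-m}\phi(x/r)$ and
$\psi_r=\phi_r-\phi_{2r}$. We use the following standard fact about
probability measures $\nu$. For $0<\gamma<1$,
\begin{equation}\label{holder}
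\|\psi_r*\nu\|_\infty\le Cr^\gamma\ \text{ for all dyadic }r\le1
\quad\Longrightarrow\quad\nu\text{ has a $\gamma$-H\"older density},
\end{equation}
with norm bounded in terms of $C$ and $\gamma$. Indeed, summing the series
gives a continuous density $F$ with $\|F-\phi_r*F\|_\infty=O(r^\gamma)$. The
identity
$\nabla\phi_r*F=\nabla\phi_r*(F-\phi_{2r}*F)+\phi_r*\nabla\phi_{2r}*F$ then
gives $\|\nabla\phi_r*F\|_\infty=O(r^{\gamma-1})$.

Both main proofs argue by contradiction along a sequence of scales
$\delta\to0$, with $1/\delta$ an integer. The integer $N$ and the indices
$t,u,v,k$ below stay fixed as $\delta\to0$. We write $A\lessapprox B$ if
$A\le\delta^{-o(1)}B$, uniformly in the remaining variables. It is enough for
this that $A\le\delta^{-\eta}B$ holds eventually for each fixed $\eta>0$. We
write $A\asymp B$ if $A/B$ is bounded above and below.

From now on $\log$ is taken to base $1/\delta$, also in the definitions of
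entropy $H$ and mutual information $I$. For a random vector $Z$ let $[Z]_u$ be
the cube of the standard grid of mesh $\delta^u$ that contains $Z$. All our
discrete variables take $\delta^{-O(1)}$ values. Hence events of probability
$o(1)$, and ambiguities between $\delta^{-o(1)}$ values, affect entropies by
$o(1)$ only. We pass to a subsequence along which all the entropies under
consideration converge. \emph{Relations between entropies always refer to
these limits.}

The following structure appears in both proofs. Let $(\cW_0,p_0)$ be a
probability space. For $1\le t\le N$ let $\cW_t$ be a finite set, with weights
$p_t(w)\ge\delta^{O(1)}$ of total mass at most $1$. We denote products of these
measures by $p$. Given a measurable $\Omega\subset\cW_0\times\dots\times\cW_N$,
let $(W_0,\dots,W_N)$ have law $\PP=p|_\Omega/p(\Omega)$, and put
$\cF_t=(W_0,\dots,W_t)$. Let $\theta\in\R^d$ and $Z_0\in\R^m$ be bounded
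functions of $W_0$. Let $\pi_\theta(w)\in\R^m$ be given for $w\in\cW_t$,
$t\ge1$, and set
\[
Z_t=Z_{t-1}-\pi_\theta(W_t).
\]
For $\beta\ge0$ we call these data a \emph{$\beta$-scheme} if:
\begin{enumerate}
\item[(S1)] $|Z_t|=O(\delta^t)$ on $\Omega$, and for $w\in\cW_t$ the map
$\theta\mapsto\pi_\theta(w)$ has Lipschitz constant $\lessapprox\delta^{t-1}$;
\item[(S2)] $p_t\{w:|\pi_\theta(w)-z|\le\delta^t\}\lessapprox\delta^\beta$ for all
$t\ge1$, all $z$, and all values of $\theta$ that occur on $\Omega$;
\item[(S3)] $p(\Omega)\gtrapprox\delta^{N\beta}$.
\end{enumerate}

\subsection{Auxiliary lemmas}

\begin{lem}\label{L5}
In a $\beta$-scheme the following hold for $0\le t<N$.

(i) The law of $W_0$ is $\lessapprox p_0$.

(ii) On an $\cF_t$-measurable event $E_t$ of probability $1-o(1)$, for all
$k\le N-t$ and all $w$,
\[
\PP\big((W_{t+1},\dots,W_{t+k})=w\mid\cF_t\big)\lessapprox\delta^{-k\beta}p(w).
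\]

(iii) $I(W_{t+1};\cF_t)\le\beta$. Moreover $I(W_{t+1};\cF_t\mid\cC)=0$ for every
discrete function $\cC$ of $\cF_t$ that determines $[Z_t]_{t+1}$ and
$[\theta]_1$.

(iv) If $t+1\le u\le u'\le t+v$, then
\[
H([Z_{t+1}]_{u'}\mid[Z_{t+1}]_u,[\theta]_v)\ge H([Z_t]_{u'}\mid[Z_t]_u,[\theta]_v).
\]
\end{lem}

\begin{proof}
By (S1) and (S2), the possible values of $W_{t+1}$ given $\cF_t$ have total
weight $\lessapprox\delta^\beta$. Let $\varrho_t$ be the density of the law of
$\cF_t$ with respect to $p$. Then
$\varrho_t\lessapprox\delta^{(N-t)\beta}/p(\Omega)\lessapprox\delta^{-t\beta}$,
which gives (i). Also $p\{\varrho_t>0\}\lessapprox\delta^{t\beta}$, so
$\varrho_t\gtrapprox\delta^{-t\beta}$ with probability $1-o(1)$. Bounding
$\varrho_{t+k}/\varrho_t$ gives (ii).

Write $W=W_{t+1}$. For a function $X$ of $\cF_t$ put
$J(X)=\EE\log\big(\PP(W\mid X)/p(W)\big)$, so that
$I(W;\cF_t\mid X)=J(\cF_t)-J(X)$. By (ii) we have $J(\cF_t)\le\beta+o(1)$. For
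constant $X$ we have $J(X)\ge0$. By (S1) and (S2), the values of $W$ compatible
with a given value of $\cC$ have weight $\lessapprox\delta^\beta$, so
$J(\cC)\ge\beta-o(1)$ by Jensen's inequality. This proves (iii).

The left side of (iv) does not increase if we also condition on $W$. Together
$W$ and $[\theta]_v$ determine $Z_t-Z_{t+1}$ up to $\delta^{t+v-o(1)}$, so the
result equals $H([Z_t]_{u'}\mid[Z_t]_u,[\theta]_v,W)$. By (iii) the
conditioning on $W$ can now be dropped.
\end{proof}

The next lemma is purely numerical. In the application, $e(t,v,u)$ is the
entropy that $Z_t$ lacks between the scales $\delta^{u-1}$ and $\delta^u$, when
$\theta$ is known up to $\delta^v$.

\begin{lem}\label{L6}
Let $c_0\ge1$ be an integer, and let $e(t,v,u)\in[0,m]$ be given for integers
$t\le0$, $v\ge1$ and $u>t$. Put
\begin{equation}\label{fD}
f(t,v)=e(t,v,t+v),\qquad D(t,v)=\sum_{u=t+1}^{t+v}e(t,v,u).
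\end{equation}
Assume that:
\begin{enumerate}
\item[(a)] $e$ is nondecreasing in $v$, and $e(t,v,u)\le e(t-1,v,u)$ whenever
$t<u<t+v$;
\item[(b)] $D(t,v+1)\ge D(t,v)+2f(t+1,v)$ for $t<0$;
\item[(c)] $\sum_{u=t+1}^{t+k}e(t,v,u)\le D(t-c_0k,(c_0+1)k)$ for all $k\ge1$.
\end{enumerate}
Then $f\equiv0$.
\end{lem}

\begin{proof}
Three consequences of (a) will be used:
\begin{gather}
f(t,v)\le f(t-1,v+1),\label{a1}\\
e(t,v,u)\le f(u-v,v)\quad\text{for }t<u\le t+v,\label{a2}\\
D(t,v+1)-f(t,v+1)\le D(t-1,v+1).\label{a3}
\end{gather}

We first show that for all integers $T\le-1$ and $1\le v\le L$,
\begin{equation}\label{avg}
\min_{T-L<t\le T}D(t,v)\le C_0v^{3/2}L^{-1/2},
\end{equation}
where $C_0$ depends only on $m$. Let $q=(3/4)^{1/L}$ and
$S(v)=\sum_{t\le T}q^{T-t}D(t,v)$. By \eqref{a2},
$D(t,v)\le\sum_{i=0}^{v-1}f(t-i,v)$. Together with (b) this gives, for $v\le L$,
\[
S(v)\le vq^{-v}\sum_{t\le T}q^{T-t}f(t+1,v)\le\frac{2v}{3}\big(S(v+1)-S(v)\big).
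\]
Thus $S(v+1)\ge(1+\frac3{2v})S(v)$, and so $S(v)=O((v/L)^{3/2}S(L))$. Since
$S(L)\le mL/(1-q)=O(L^2)$, and $q^{T-t}\ge3/4$ for $T-L<t\le T$, we get
\eqref{avg}.

Suppose that $M=\sup f>0$. Choose $0<\eta<1/(c_0+1)$ with
$C_0(c_0+1)^{3/2}\eta^{1/2}\le M/2$, and put $\epsilon=M\eta/10$. Choose
$t_1,v_1$ with $f(t_1,v_1)\ge M-\epsilon$, and let $u_1=t_1+v_1$. If $v\ge v_1$
and $t=u_1-1-v$, then $f(t+1,v)\ge M-\epsilon$ by \eqref{a1}. Hence \eqref{a3}
and (b) give
\[
D(t-1,v+1)\ge D(t,v)+2f(t+1,v)-f(t,v+1)\ge D(t,v)+M-2\epsilon.
\]
By induction,
\begin{equation}\label{low}
D(u_1-1-v,v)\ge(M-2\epsilon)(v-v_1)\quad\text{for }v\ge v_1.
\end{equation}

Let $L$ be large and $k=\lfloor\eta L\rfloor$. By \eqref{avg} there is
$v\in[L,2L)$ such that $t=u_1-1-v$ satisfies $D(t-c_0k,(c_0+1)k)\le Mk/2$.
Estimate the first $k$ terms of $D(t,v)$ by (c), and the others by \eqref{a2}.
This yields $D(t,v)\le Mv-Mk/2$. Comparing with \eqref{low} gives
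$Mk/2\le4\epsilon L+Mv_1$. Letting $L\to\infty$ we obtain
$M\eta/2\le4\epsilon$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

After a translation we may assume that $0\in K$. After decreasing $s$ we may
assume that $s<m+1$ and that $\mu$ has finite $s$-energy. For a word $w$ over
$\Lambda$ define $\varphi_w,r_w,h_w,p_w$ by composition and multiplication. Put
\begin{align*}
M_r(V)&=\sup_x\,\mu\{y:|P_{V^\perp}(x-y)|\le r\},\\
F_r(V,x)&=\int\psi_r(P_{V^\perp}(x-y))\,d\mu(y).
\end{align*}
Let $\alpha\in[0,m]$ be the infimum of all $\alpha'\ge0$ for which there is
$\epsilon>0$ with $\xi_G\{V:M_r(V)>r^{m-\alpha'}\}\le r^\epsilon$ for all small
$r$.

\begin{prop}\label{P7}
There is $\epsilon>0$ such that for all small dyadic $r$,
\[
\xi_G\{V:\sup\nolimits_x|F_r(V,x)|>r^{\epsilon-\alpha}\}\le r^\epsilon.
\]
\end{prop}

The theorem follows from this. Suppose that $\alpha>0$, and take
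$\epsilon<\alpha/2$. Write $\phi_r=\phi_{r_1}+\sum_{r\le r'<r_1}\psi_{r'}$, with
$r'$ and $r_1\asymp r^{\alpha/2m}$ dyadic. Outside a set of $V$ of measure
$O(r_1^\epsilon)$ we get
$\|\phi_r*P_{V^\perp}\mu\|_\infty=O(r^{\epsilon-\alpha})$, and therefore
$M_r(V)=O(r^{m-\alpha+\epsilon})$. This contradicts the definition of $\alpha$.
So $\alpha=0$, and the Borel--Cantelli lemma and \eqref{holder} finish the
proof.

\begin{proof}[Proof of Proposition \ref{P7}]
If the proposition fails, then along a sequence $r\to0$ there are sets
$\cB\subset G$ of measure $r^{o(1)}$, and a measurable choice of points $x(V)$,
with
\begin{equation}\label{bad}
|F_r(V,x(V))|\ge r^{-\alpha+o(1)}\quad\text{for }V\in\cB.
\end{equation}
Fix $N\ge1$, let $\kappa=1/(m+2)$, and choose $\delta$ with
$r\asymp\delta^{N+\kappa}$.

\emph{Step 1: construction of a scheme.} Let $\cW$ be the set of words $w$ with
$r_w\le\delta$ that have no proper prefix with this property. As $\Gamma$ is
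virtually abelian, it has polynomial growth. So words of length
$O(\ln(1/\delta))$ have only $\delta^{-o(1)}$ different linear parts. After
removing at most half of the measure of $\cB$, we may assume that
\begin{equation}\label{upper}
M_\rho(h_w^{-1}V)\lessapprox\rho^{m-\alpha}
\end{equation}
for all such words $w$, all $V\in\cB$ and all $\rho\ge\delta^{N+1}$. To see
this fix $\eta>0$. For dyadic $\rho\le\delta^\eta$ use the definition of
$\alpha$ with $\alpha'=\alpha+\eta$. The union of the exceptional sets has
measure at most a fixed positive power of $\delta$, which is $o(\xi_G(\cB))$.
For $\rho>\delta^\eta$ use $M_\rho\le1$. Then let $\eta\to0$ slowly.

By self-similarity,
\[
F_r(V,x)=\sum_{w\in\cW^N}p_wr_w^{-m}F_{r/r_w}(h_w^{-1}V,\varphi_w^{-1}x).
\]
In every nonzero term, $\varphi_wK$ lies within $O(\delta^N)$ of $V_x$. By
\eqref{upper} these terms have total weight $\lessapprox\delta^{N(m-\alpha)}$,
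and in each of them $|F_{r/r_w}|\lessapprox\delta^{-\kappa\alpha}$. So
\eqref{bad} implies that for each $V\in\cB$ the words with
\begin{equation}\label{badword}
|F_{r/r_w}(h_w^{-1}V,\varphi_w^{-1}x(V))|\gtrapprox\delta^{-\kappa\alpha}\ge1
\end{equation}
have total weight $\gtrapprox\delta^{N(m-\alpha)}$.

Let $d=m(n-m)$, and regard $\theta\in[-1,1]^d$ as an $m\times(n-m)$ matrix. For
$y=(y^{(1)},y^{(2)})\in\R^m\times\R^{n-m}$ put
$\pi_\theta y=y^{(1)}+\theta y^{(2)}$. Up to a permutation of the coordinates,
each $V$ is of the form $V^\theta=\ker\pi_\theta$. In such a chart $\xi_G$ is
comparable to Lebesgue measure, and $|P_{V^\perp}y|\asymp|\pi_\theta y|$.

By pigeonholing we may fix the chart, and the linear part of each of the $N$
blocks of $w=w_1\cdots w_N$. This costs a factor $\delta^{o(1)}$ in the measure
of the set of pairs $(V,w)$ satisfying \eqref{badword}. Let $\Omega$ be the
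remaining set of tuples $(\theta,w_1,\dots,w_N)$. Let $\cW_t\subset\cW$ consist
of the words with the linear part prescribed for the $t$-th block, with weights
$p_w$. Let $W_0=\theta$, with $p_0$ normalized Lebesgue measure. We have
\[
\varphi_{w_1\cdots w_t}(y)=R_ty+y_1+\dots+y_t,\qquad y_t=R_{t-1}\varphi_{w_t}(0),
\]
where $R_t$ is a fixed linear similarity of ratio $\asymp\delta^t$ and $R_0$ is
the identity. Set $Z_0=\pi_\theta x(V^\theta)$ and
$\pi_\theta(w_t)=\pi_\theta y_t$. Then (S1) and (S3) hold with
$\beta=m-\alpha$.

The point $R_t^{-1}(y_{t+1}+\dots+y_{t+l})$ lies in the cylinder
$\varphi_{w_{t+1}\cdots w_{t+l}}K$, whose diameter is $O(\delta^l)$. Hence, for
all $y$,
\begin{equation}\label{frost}
p\{|y_{t+1}+\dots+y_{t+l}-y|\le\rho\delta^t\}=O(\rho^s)\quad\text{for }\rho\ge\delta^l.
\end{equation}
Also, for all $y,z$, all $\delta\le\rho\le1$, and all $\theta$ that occur,
\begin{equation}\label{twoends}
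p\{|y_{t+1}-y|\le\rho\delta^t,\ |\pi_\theta y_{t+1}-z|\le\delta^{t+1}\}
\lessapprox\rho^s(\delta/\rho)^{m-\alpha}.
\end{equation}
Indeed, the left side is at most the $\mu$-measure of the intersection of a ball
of radius $O(\rho)$ with the $O(\delta)$-neighbourhood of a translate of
$R_t^{-1}V^\theta$. Decompose $\mu$ into cylinders of size $\asymp\rho$. Those
meeting the ball have total weight $O(\rho^s)$, and \eqref{upper} applies inside
each of them. Taking $\rho=1$ gives (S2). So we have an $(m-\alpha)$-scheme.

For $0\le t\le N$, $v\ge1$ and $u>t$ define
\[
e(t,v,u)=m-H([Z_t]_u\mid[Z_t]_{u-1},[\theta]_v)\in[0,m],
\]
and define $f$ and $D$ by \eqref{fD}. Lemma \ref{L5}(i) gives
$H([\theta]_v)=dv$, and (S1) gives $H([Z_t]_t)=0$. Therefore
\begin{equation}\label{Dent}
D(t,v)=(m+d)v-H([Z_t]_{t+v},[\theta]_v).
\end{equation}
Condition (a) of Lemma \ref{L6} follows from Lemma \ref{L5}(iv) and the fact
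that conditioning reduces entropy.

\emph{Step 2: $f(N,1)\ge\kappa(s-m)$.} Let $\rho=r/\|R_N\|\asymp\delta^\kappa$.
For $z$ in a bounded subset of $\R^m$ put
\[
\Phi(\theta,z)=F_\rho\big(R_N^{-1}V^\theta,R_N^{-1}(\delta^Nz,0)\big).
\]
By \eqref{badword}, $|\Phi(\theta,\delta^{-N}Z_N)|\gtrapprox1$ on $\Omega$. We
have $|\widehat{\psi_1}(\xi)|^2=O(|\xi|^{s-m})$. So Plancherel's theorem and
integration over $G$ give
\[
\|\Phi\|_2^2\le C\rho^{s-m}\int_{\R^n}|\widehat\mu(\xi)|^2|\xi|^{s-n}\,d\xi
=O(\delta^{\kappa(s-m)}),
\]
the integral being a multiple of the $s$-energy. The Lipschitz constant of
$\Phi$ is $O(\rho^{-m-1})$, so it oscillates by $O(\delta^\kappa)$ on a cube of
side $\delta$. It follows that $([Z_N]_{N+1},[\theta]_1)$ takes
$\lessapprox\delta^{-m-d+\kappa(s-m)}$ values. Now use \eqref{Dent} and
$f(N,1)=D(N,1)$.

\emph{Step 3: condition (b) holds for $t<N$.} Put $u=t+v$ and
\[
\cC=([Z_t]_u,[\theta]_v),\qquad X=([Z_t]_{u+1},[\theta]_{v+1}).
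\]
Let $W=W_{t+1}$, and let $W'$ be a conditionally independent copy of $W$ given
$\cF_t$. Denote by $y,y'$ and $Z,Z'$ the corresponding values of $y_{t+1}$ and
$Z_{t+1}$. Conditional independence and Lemma \ref{L5}(iii) give
$I(W,W';\cF_t\mid\cC)\le2I(W;\cF_t\mid\cC)=0$. Hence, by \eqref{Dent},
\begin{equation}\label{b1}
H(X\mid\cC,W,W')=H(X\mid\cC)=m+d-D(t,v+1)+D(t,v).
\end{equation}

By Lemma \ref{L5}(ii) and \eqref{twoends}, for fixed $0<\eta<1$,
\[
\PP(|y-y'|\le\delta^{t+\eta})\le o(1)+\delta^{\eta(s-m)-o(1)}=o(1).
\]
So $|y-y'|\gtrapprox\delta^t$ with probability $1-o(1)$. Since
$\pi_\theta(y-y')=Z'-Z$ is $O(\delta^{t+1})$, the vector $q=(y-y')^{(2)}$ then
satisfies $|q|\gtrapprox\delta^t$. On this event, $W,W',[Z]_{u+1},[Z']_{u+1}$
determine $\theta q/|q|\in\R^m$ up to $\delta^{v+1-o(1)}$. Given also
$[\theta]_v$, there remain $\lessapprox\delta^{-(d-m)}$ possibilities for
$[\theta]_{v+1}$. Each of them leaves $O(1)$ possibilities for $[Z_t]_{u+1}$,
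because $Z_t=Z+\pi_\theta y$. Consequently
\[
H(X\mid\cC,W,W')\le2H([Z]_{u+1}\mid\cC,W)+d-m.
\]
Finally, $\cC$ and $W$ leave $O(1)$ possibilities for $[Z]_u$, so
\[
H([Z]_{u+1}\mid\cC,W)\le H([Z_{t+1}]_{u+1}\mid[Z_{t+1}]_u,[\theta]_v)=m-f(t+1,v).
\]
Together with \eqref{b1} this is (b).

\emph{Step 4: condition (c) holds for $c_0k\le t\le N$, with
$c_0=\lceil m/(s-m)\rceil$.} Put $l=c_0k$, $t'=t-l$ and $v'=l+k$. Then
$sl\ge mv'$ and $t'+v'=t+k$. Let $U$ and $U'$ be the values of
$y_{t'+1}+\dots+y_t$ for two choices of $(w_{t'+1},\dots,w_t)$. For a large
constant $C$ consider
\[
p\times p\,\big\{|z-\pi_\theta U|\le C\delta^t,\ |\pi_\theta(U-U')|\le C\delta^{t+k}\big\},
\]
where $\theta\in[-1,1]^d$ and $|z|\le C\delta^{t'}$. Let $Q$ be the supremum of
this quantity over a cell $([z]_{t+k},[\theta]_{v'})$. Moving within a cell has
only the effect of changing $C$. The Lebesgue measure of
$\{\theta:|\pi_\theta y|\le\epsilon\}$ is $O((\epsilon/|y|)^m)$. So, integrating
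first in $z$ and then in $\theta$, the average of $Q$ over all cells is at most
a constant times
\[
\delta^{ml}\iint\min\Big\{1,\frac{\delta^{m(t+k)}}{|U-U'|^m}\Big\}\,dp\,dp
=O\big(\delta^{ml}(\delta^{sl}+\delta^{mv'})\big)=O(\delta^{m(l+v')}).
\]
Here we separated the pairs with $|U-U'|\le\delta^t$, and used \eqref{frost} on
dyadic shells for the others.

Now evaluate $Q$ at the random cell $X=([Z_{t'}]_{t+k},[\theta]_{v'})$, where
$\delta^{O(1)}\le Q(X)\le1$. By Jensen's inequality and \eqref{Dent},
\[
\EE\log Q(X)\le\log\sum_{\text{cells}}Q-H(X)\le-m(l+v')+D(t',v')+o(1).
\]
On the event $E_{t'}$ of Lemma \ref{L5}(ii), two conditionally independent
copies of $[Z_t]_{t+k}$ given $\cF_{t'}$ coincide with probability
$\lessapprox\delta^{-2ml}Q(X)$. Entropy is at least minus the logarithm of the
collision probability. Therefore, for every $v$,
\[
H([Z_t]_{t+k}\mid[\theta]_v)\ge H([Z_t]_{t+k}\mid\cF_{t'})
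\ge m(l+v')-2ml-D(t',v')=mk-D(t',v').
\]
This is (c).

\emph{Step 5: conclusion.} We have constructed an array $e=e_N$ for each $N$.
Along a subsequence of $N\to\infty$, the numbers $e_N(t+N,v,u+N)$ converge for
all $t\le0$, $v\ge1$ and $u>t$. The limit satisfies (a), (b) and (c). By Step 2
it has $f(0,1)\ge\kappa(s-m)>0$. This contradicts Lemma \ref{L6}.
\end{proof}

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{C3}}

\begin{proof}[Proof of Theorem \ref{T2}]
Under the SSC the measure $\mu$ is self-similar and $\mu(B(x,r))=O(r^s)$, so
Theorem \ref{T1} applies. Equip $\overline\Gamma$ with Haar measure. For $x\in K$
and $h\in\overline\Gamma$ let $\Theta_V(x,h)$ be the lower $m$-dimensional density
of $P_{(hV)^\perp}\mu$ at $P_{(hV)^\perp}x$. We use two criteria from
\cite[Theorems 1(iii) and 4(iii)]{Ra1}.
\begin{itemize}
\item If $\Theta_V$ is essentially bounded on $K\times\overline\Gamma$ for a.e.
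$V$, then $\cH^{s-m}(K\cap V_x)>0$ for a.e. $(x,V)$.
\item If $1/\Theta_V$ is essentially unbounded for a.e. $V$, then
$\mathcal P^{s-m}(K\cap V_x)=\infty$ for a.e. $(x,V)$.
\end{itemize}
By Theorem \ref{T1} and Fubini's theorem, for a.e. $V$ the measure
$P_{(hV)^\perp}\mu$ has a continuous, compactly supported density for a.e. $h$.
If $\Gamma$ is finite, these finitely many densities have a common bound. This
gives positivity in (i), and finiteness is part of the slicing theorem. In
general, for each $\epsilon>0$ such a density takes values in $(0,\epsilon)$ on a
nonempty open set, and this set has positive projected measure. So $1/\Theta_V$
is essentially unbounded, which gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Among the minimal words $w$ with $r_w\le\rho$, choose a maximal family for which
the sets $\varphi_wK$ are disjoint. The $O(\rho)$-neighbourhoods of these sets
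cover $K$, so the family has at least $\rho^{-\dim_HK+o(1)}$ members as
$\rho\to0$. For small $\rho$ it thus generates a subset of $K$ with the SSC and
dimension greater than $m$. Its group is a subgroup of $\Gamma$. Apply Theorem
\ref{T1} to the natural measure of this subset.
\end{proof}

\section{Proof of Theorem \ref{T4}}\label{S4}

A bound that holds for \emph{all} $\lambda$ is needed here. So $\lambda$ will be
an arbitrary function of the random parameter $a$, and the pair $(a,\lambda)$
need not have full entropy. For this reason we replace Lemma \ref{L6} by an
argument based on an inverse theorem.

\subsection{Preliminaries}

Fix $b$, and a compact interval $\cA_0\subset(0,\frac12)$ on which $d_a+d_b>1$.
Choose an integer $q\ge3$ such that $(1-2/q)d_a+d_b>1$ on $\cA_0$. By the
symmetry of $\mu_a$ it suffices to treat $\lambda>0$. For $\theta=(a,\lambda)$ let
$\nu^0_\theta$ be the law of
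\begin{equation}\label{sum}
\lambda\sum_{l\ge0}\omega_la^l+\sum_{l\ge0}\omega'_lb^l,
\end{equation}
with independent uniform digits in $\{0,1\}$. Up to bounded rescalings these are
the measures in the theorem. Let $\nu^1_\theta$ be the law obtained by omitting
the terms $\omega_la^l$ with $l\equiv0\pmod q$. Let $\nu^2_\theta$ be obtained by
omitting also those with $l\equiv1\pmod q$.

We use three known results. In the third, $\|\cdot\|_2$ is the $\ell^2$ norm of
a discrete measure.

\smallskip
(K1) \cite[Theorems 1.11 and 7.2, Lemma 1.7]{Sh2}. Take the natural measures on
two homogeneous self-similar subsets of $\R$ with the SSC. Assume that their
dimensions have sum greater than $1$, and that the logarithms of their
contraction ratios are rationally independent. Scale the first measure by
$\lambda$ and convolve it with the second. Then for every $\epsilon>0$ the result
gives mass $O(r^{1-\epsilon})$ to each interval of length $r$, uniformly for
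$\lambda$ in compact subsets of $(0,\infty)$.

\smallskip
(K2) (Erd\H os--Kahane, see \cite[Section 6]{PSS} and \cite{Sh1}.) For a.e.
$\rho\in(0,1)$, the Fourier transform of the law of $\sum_l\omega_l\rho^l$ is
$O(|\xi|^{-\sigma})$ for some $\sigma=\sigma(\rho)>0$.

\smallskip
(K3) (A consequence of \cite[Theorem 2.1]{Sh2}.) Given $\epsilon>0$ and
$\Delta_0$, there are an integer $\Delta\ge\Delta_0$ and $\epsilon'>0$ such that
the following holds for all large $\ell$, with $M=\ell\Delta$. Let $\zeta,\eta$
be probability measures on $2^{-M}\Z\cap[0,\frac12)$ with
$\|\zeta*\eta\|_2\ge2^{-\epsilon'M}\|\zeta\|_2$. Then there are sets
$X\subset\operatorname{supp}\eta$ and $\mathcal S\subset\{0,\dots,\ell-1\}$ with
\[
\eta(X)\ge2^{-\epsilon M},\qquad
\Delta|\mathcal S|\le\log_2\|\zeta\|_2^{-2}+\epsilon M,
\]
such that for each level $0\le i<\ell$ outside $\mathcal S$, the part of $X$ in
any interval of length $2^{-i\Delta}$ is covered by three intervals of length
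$2^{-(i+1)\Delta}$.

\smallskip
For all but countably many $a$, (K1) applies to $\nu^2_\theta$, which is a
convolution factor of $\nu^1_\theta$. Hence
\begin{equation}\label{flat}
\nu^j_\theta(B(x,r))\le C_\epsilon r^{1-\epsilon}\qquad(j=1,2,\ \epsilon>0).
\end{equation}
In particular $\int_{|\xi|\le R}|\widehat{\nu^2_\theta}|^2=O(R^\epsilon)$. For a.e.
$a$ the remaining factor of $\nu^1_\theta$ has power Fourier decay, by (K2) with
$\rho=a^q$. So for some $0<\sigma<1$ the integral
$\int|\widehat{\nu^1_\theta}(\xi)|^2|\xi|^\sigma d\xi$ is finite, and
\begin{equation}\label{L2}
\|\psi_r*\nu^1_\theta\|_{L^2}^2\le Cr^\sigma.
\end{equation}
Both bounds are uniform for $\lambda$ in compact subsets of $(0,\infty)$. Up to a
null set, $\cA_0$ is a countable union of measurable sets $\cA$ on each of which
$\sigma$ and all these constants can be chosen independently of $a$. Fix such a
set $\cA$, and $T>1$.

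\begin{prop}\label{P8}
There is $\epsilon>0$ such that for all small dyadic $r$ the set
\[
\{a\in\cA:\|\psi_r*\nu^0_{(a,\lambda)}\|_\infty>r^\epsilon
\text{ for some }\lambda\in[1/T,T]\}
\]
has Lebesgue measure at most $r^\epsilon$.
\end{prop}

Suppose that this fails. Then along a sequence $r\to0$ there are sets
$\cB\subset\cA$ of measure $r^{o(1)}$, and measurable functions
$\lambda(a)\in[1/T,T]$ and $x(a)$, such that
\begin{equation}\label{bad2}
|\psi_r*\nu^0_\theta(x(a))|\ge r^{o(1)}\quad\text{for }a\in\cB,\ \theta=(a,\lambda(a)).
\end{equation}
We may assume that $\cB$ lies within $1/\ln(1/r)$ of some $a_0\in\cA_0$. Then
$a^l\asymp a_0^l$ for $a\in\cB$ and $l=O(\ln(1/r))$.

Put $k_0=\lceil4/\sigma\rceil$ and $k=2k_0+1$. Let $N$ be a large integer, to be
chosen at the end, and take $\delta$ with $r\asymp\delta^{N+k_0}$. For
$0\le t\le N$ choose integers $l_t\in q\Z$ and $l'_t$ with
$a_0^{l_t}\asymp b^{l'_t}\asymp\delta^t$, where $l_0=l'_0=0$. The implied constants
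here do not depend on $N$.

Let $W_0$ consist of $a$ and all the digits $\omega_l$ with $q\mid l$. Let $p_0$
be the product of Lebesgue measure on $(0,1)$ and the uniform measure on these
digits. For $t\ge1$ let $W_t$ consist of the digits $\omega_l$ with
$l_{t-1}\le l<l_t$ and $q\nmid l$, and the digits $\omega'_l$ with
$l'_{t-1}\le l<l'_t$. We take $p_t$ uniform. Let $\pi_\theta(W_t)$ be the
corresponding part of \eqref{sum}, and put
$Z_0=x(a)-\lambda\sum_{q\mid l}\omega_la^l$.

The unused digits contribute a copy of $\nu^1_{\theta^*}$ scaled by $b^{l'_N}$,
where $\theta^*=(a,\lambda a^{l_N}b^{-l'_N})$. So $\psi_r*\nu^0_\theta(x(a))$ is
the average over all digits of $b^{-l'_N}\Phi$, where
\[
\Phi=(\psi_\rho*\nu^1_{\theta^*})(b^{-l'_N}Z_N),\qquad\rho=rb^{-l'_N}\asymp\delta^{k_0}.
\]
By \eqref{flat} we have $|\Phi|\lessapprox1$. Also $\Phi=0$ unless
$|Z_N|=O(\delta^N)$, and for given $W_0$ this has probability
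$\lessapprox\delta^N$. Thus \eqref{bad2} yields a set $\Omega$, with
$p(\Omega)\gtrapprox\delta^N$, on which $a\in\cB$ and $|\Phi|\gtrapprox1$. This is a
$1$-scheme: (S1) is immediate, and (S2) follows from \eqref{flat} after
rescaling.

We make one more reduction. Consider the finitely many variables
$X=([Z_t]_u,[\theta]_v)$ with $t\le N$ and $0\le u,v\le N+k$. Write $\PP(X)$ for
the probability of the value taken by $X$. By pigeonholing, pass to a subset of
$\Omega$ of relative measure $\delta^{o(1)}$ on which each $\log\PP(X)$ is constant
up to $o(1)$. We still have a $1$-scheme. The new probabilities are
$\lessapprox$ the old ones, and they are $\gtrapprox$ the old ones with new
probability $1-o(1)$. So, in the new scheme,
\begin{equation}\label{unif}
\PP(X)=\delta^{H(X)+o(1)}\quad\text{with probability }1-o(1).
\end{equation}
For $0\le t\le N$ define
\begin{align*}
\chi_t&=H([Z_t]_{N+k}\mid[Z_t]_N,[\theta]_{N-t+k}),\\
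\gamma_t&=H([\theta]_{N-t+1}\mid[Z_t]_N,[\theta]_{N-t})\in[0,2],
\end{align*}
and let $c=\min_{\cA_0}d_a/q$.

\subsection{Auxiliary lemmas}

\begin{lem}\label{L9}
We have $0\le\chi_0\le\dots\le\chi_N\le k-4$ and $\sum_{t=1}^N\gamma_t\ge cN$.
\end{lem}

\begin{proof}
Monotonicity follows from Lemma \ref{L5}(iv) and the fact that conditioning
reduces entropy. As a function of $\theta$ and $\delta^{-N}Z_N$, the quantity
$\Phi$ has Lipschitz constant $\lessapprox\rho^{-2}$. So it oscillates by at most
$\delta^{1-o(1)}$ on cubes of side $\delta^k$. Apply \eqref{L2} to one value of
$\theta$ that occurs in a given cell $[\theta]_k$. It shows that, given this cell,
$[Z_N]_{N+k}$ takes $\lessapprox\delta^{-k}\rho^\sigma=O(\delta^{4-k})$ values. Hence
$\chi_N\le k-4$.

Put $g_t=H([Z_t]_N,[\theta]_{N-t})$, so that $g_N=0$. For fixed $a$, the uniform
measure on the digits of $W_0$ gives each value of $[Z_0]_N$ mass
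$O(\delta^{cN})$. By Lemma \ref{L5}(i), each value of $([Z_0]_N,[\theta]_N)$
therefore has probability $\lessapprox\delta^{N+cN}$. So $g_0\ge N+cN$. For
$t\ge1$, (S1) and Lemma \ref{L5}(iii) give
\begin{align*}
g_t+\gamma_t&\ge H([Z_t]_N,[\theta]_{N-t+1}\mid W_t)\\
&=H([Z_{t-1}]_N,[\theta]_{N-t+1}\mid W_t)\ge g_{t-1}-1.
\end{align*}
Now sum over $t$.
\end{proof}

In the next two lemmas $0\le t\le N-k$ and $v=N-t$. We put
$\cW=\cW_{t+1}\times\dots\times\cW_{t+k}$, and for $w\in\cW$ we let $\pi_\theta(w)$
be the sum over its $k$ blocks. A \emph{slice} is a set
\[
S=\{w\in\cW:|\pi_{\theta_0}(w)-z_0|\le\delta^{t+k-o(1)}\},
\]
where $z_0\in\R$ and $\theta_0$ is a value of $\theta$. By \eqref{flat},
$p(S)\lessapprox\delta^k$. Given $S$ and two values $\tau,\tau'$ of $\theta$, let
$\eta_{\tau,\tau'}$ be the image of $\delta^{-k}p|_S$ under the map
$w\mapsto\pi_\tau(w)-\pi_{\tau'}(w)$, rounded to the grid $\delta^{N+k}\Z$. Its mass
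is $\lessapprox1$.

\begin{lem}\label{L10}
There is $0<\epsilon_1\le c/2$, independent of $N$, with the following property.
Let $\zeta$ be a measure of mass at most $1$ on $\delta^{N+k}\Z$, supported in an
interval of length $\delta^N$, with $\|\zeta\|_2^2\lessapprox\delta^\chi$ for some
$\chi\le k-4$. If $\delta^{v+1}\le|\tau-\tau'|\le2\delta^v$, then for small $\delta$
\[
\|\zeta*\eta_{\tau,\tau'}\|_2\le\delta^{\chi/2+\epsilon_1}.
\]
\end{lem}

\begin{proof}
The positive constants $c_1,c_2,c_3,C_1,L$ below depend only on $\cA_0$, $b$ and
$q$.

\emph{The coefficients.} Write $\tau=(a,\lambda)$ and $\tau'=(a',\lambda')$, and put
$x=\ln(\lambda'/\lambda)$ and $y=\ln(a'/a)$. The digits $\omega'_l$ cancel in the
difference, so
\[
\pi_\tau(w)-\pi_{\tau'}(w)=\sum_{l_t\le l<l_{t+k},\ q\nmid l}\omega_l\,s_l,
\]
where
\[
s_l=\lambda a^l-\lambda'a'^{\,l}=-(1+o(1))\lambda a^l(x+ly).
\]
We call this sum the value of $w$. Call an index $l\in[l_t,l_{t+k})$
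\emph{regular} if $|x+ly|\ge L|y|$, where $L$ is a large constant. The irregular
indices form an interval of length at most $2L$. If $l$ is regular, then
$|s_l|=\delta^{o(1)}|\tau-\tau'|a^l$, and $|x+(l+i)y|/|x+ly|$ differs from $1$ by at
most $i/L$. Since $\max\cA_0<\frac12$, for $L$ large this gives
\begin{equation}\label{sep}
\sum_{l<l'<l_{t+k}}|s_{l'}|\le(1-c_1)|s_l|,\qquad|s_{l+1}|\ge c_1|s_l|.
\end{equation}
In particular, if the $\omega$-digits of two words first differ at a regular
index $l$, then their values differ by at least $c_1|s_l|$. Along the regular
indices $|s_l|$ decreases, from a size $\gtrapprox\delta^{N+1}$ to a size
$\lessapprox\delta^{N+k}$. The support of $\eta=\eta_{\tau,\tau'}$ has diameter
$\lessapprox\delta^N$.

\emph{The inverse theorem.} Let $\epsilon<1/(2k)$ and $\Delta_0$ be parameters to
be fixed below, and take $\Delta,\epsilon'$ from (K3). Let
$\epsilon_1<\min\{k\epsilon',k\epsilon,1/4,c/2\}$, and suppose that the conclusion
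fails. Let $\bar\zeta,\bar\eta$ be the normalizations of $\zeta,\eta$ to mass $1$.
From $\|\zeta*\eta\|_2\le\|\zeta\|_2\,\eta(\R)$ we get
\[
\eta(\R)\gtrapprox\delta^{\epsilon_1},\qquad\|\bar\zeta\|_2^2\ge\delta^{k-3},\qquad
\|\bar\zeta*\bar\eta\|_2\gtrapprox\delta^{\epsilon_1}\|\bar\zeta\|_2.
\]
Take as unit of length $u_0=2^{\ell\Delta}\delta^{N+k}=\delta^{N-o(1)}$, large enough
that both supports have diameter less than $u_0/2$. Then (K3) gives sets $X$ and
$\mathcal S$ with
\begin{equation}\label{Xbig}
\eta(X)\gtrapprox\delta^{k\epsilon+\epsilon_1},\qquad
\Delta|\mathcal S|\le(k-3+k\epsilon+o(1))\log_2(1/\delta).
\end{equation}

For a level $i$ let $J_i$ be the set of regular indices $l$ with
\[
C_1u_02^{-(i+1)\Delta}\le|s_l|\le C_1^{-1}u_02^{-i\Delta},
\]
where $C_1$ is large. The range of $|s_l|$ spans at least
$(k-1-o(1))\log_2(1/\delta)/\Delta$ levels, and the irregular indices affect $O(1)$
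of them. By \eqref{sep} and \eqref{Xbig}, if $\Delta_0$ is large there are at least
$\log_2(1/\delta)/\Delta$ levels $i\notin\mathcal S$ for which $J_i$ is an interval
of at least $c_2\Delta$ consecutive indices. Call these disjoint intervals
\emph{frozen}.

Let $S'$ be the set of words in $S$ whose rounded value lies in $X$. Consider the
words in $S'$ with prescribed digits $\omega_l$ before a frozen interval $J_i$.
By \eqref{sep} their rounded values lie in an interval of length
$u_02^{-i\Delta}$, and hence in three intervals of length $u_02^{-(i+1)\Delta}$. Two
of them that differ on $J_i$ have values at least $c_1C_1u_02^{-(i+1)\Delta}$ apart.
So there are at most three possibilities for their digits in $J_i$.

\emph{Counting $S'$.} At the cost of a factor $\delta^{-o(1)}$, we may assume that
the tolerance in the definition of $S$ is $\delta^{t+k}$. Cut $[l_t,l_{t+k})$ at the
ends of the frozen intervals, and cut the sequence $(\omega'_l)$ at the matching
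scales. Reveal the digits of a uniformly random word in these at most $2\ell+1$
stages. Suppose that a stage leads from scale $\rho_1$ to scale $\rho_2<\rho_1$. For
the word to belong to $S$, the part of $\pi_{\theta_0}(w)$ revealed after this
stage must be within $O(\rho_2)$ of $z_0$. By \eqref{flat} and rescaling, this has
conditional probability at most $C(\rho_2/\rho_1)^{1-\epsilon}$. Here $C$ depends on
$\epsilon$, but not on $\Delta$ or $N$.

In a frozen stage there is a better bound. The digits $\omega_l$ take one of the
three permitted values with probability $O((\rho_2/\rho_1)^{(1-1/q)d_{a_0}})$. Given
these, the digits $\omega'_l$ meet the above requirement with probability
$O((\rho_2/\rho_1)^{d_b})$. The product is $O((\rho_2/\rho_1)^{1+c_3})$. The ratios
$\rho_2/\rho_1=a_0^{|J_i|}$ of the frozen stages have product at most
$\delta^{c_2}$. Therefore
\[
\eta(X)=\delta^{-k}p(S')\lessapprox C^{2\ell+1}\delta^{c_2c_3-k\epsilon}.
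\]
Now fix $\epsilon=\min\{1,c_2c_3\}/(5k)$. Since
$\ell=(k+o(1))\log_2(1/\delta)/\Delta$, we can then take $\Delta_0$ so large that
$C^{2\ell+1}\lessapprox\delta^{-k\epsilon}$. We get
$\eta(X)\lessapprox\delta^{3k\epsilon}$, contrary to \eqref{Xbig}.
\end{proof}

\begin{lem}\label{L11}
If $\gamma_t\ge c/2$, then $\chi_{t+k}\ge\chi_t+\epsilon_1$.
\end{lem}

\begin{proof}
Put $\cC=([Z_t]_N,[\theta]_v)$, $W=(W_{t+1},\dots,W_{t+k})$ and
$Y=[Z_{t+k}]_{N+k}$. Let $E$ be an $\cF_t$-measurable event of probability
$1-o(1)$ on which Lemma \ref{L5}(ii) holds, and on which \eqref{unif} holds for
all the variables $([Z_t]_{u'},[\theta]_{v'})$.

Fix a value of $\cC$. Since $v\ge k$, it confines $W$ to a slice $S$. In
particular
\begin{equation}\label{HW}
H(W\mid\cC)\le\log|\cW|-k.
\end{equation}
Represent each cell of $[\theta]_{v+k}$ by a value $\tau$ of $\theta$ in it, and let
$P_\tau$ be its conditional probability given $\cC$. Identify the values of
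$[Z_t]_{N+k}$ and $Y$ with points of $\delta^{N+k}\Z$, and put
\[
\zeta_\tau(z)=\PP([Z_t]_{N+k}=z,\ E\mid\cC,\tau).
\]
By \eqref{unif}, the atoms of $\zeta_\tau$ are $\lessapprox\delta^{\chi_t}$, so
$\|\zeta_\tau\|_2^2\lessapprox\delta^{\chi_t}$. Again by \eqref{unif}, those $\tau$ with
$\zeta_\tau\ne0$ that lie in a given ball of radius $\delta^{v+1}$ have total weight
$\sum P_\tau\lessapprox\delta^{\gamma_t}\le\delta^{c/2}$.

By Lemma \ref{L5}(ii) and (S1), for $w\in S$,
\[
\PP(Y=y,W=w,E\mid\cC)\lessapprox\frac{\delta^{-k}}{|\cW|}\sum_\tau P_\tau\,
\zeta_\tau\{z:|z-\pi_\tau(w)-y|\le\delta^{N+k-o(1)}\}.
\]
Square this, sum over $y$ and $w\in S$, and apply the Cauchy--Schwarz inequality
in $z$. The result is
\[
\sum_{y,w}\PP(Y=y,W=w,E\mid\cC)^2\lessapprox\frac{\delta^{-k}}{|\cW|}
\sum_{\tau,\tau'}P_\tau P_{\tau'}\|\zeta_\tau\|_2\,\|\zeta_{\tau'}*\eta_{\tau,\tau'}\|_2.
\]
The pairs with $|\tau-\tau'|<\delta^{v+1}$ contribute
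$\lessapprox\delta^{\chi_t+c/2}$ to the last sum. By Lemmas \ref{L9} and \ref{L10},
the other pairs contribute $\lessapprox\delta^{\chi_t+\epsilon_1}$.

This holds for every value of $\cC$. Up to $o(1)$, the entropy $H(Y,W\mid\cC)$ is
at least $-\EE[1_E\log\PP(Y,W,E\mid\cC)]$. So Jensen's inequality gives
\[
H(Y,W\mid\cC)\ge\log|\cW|-k+\chi_t+\epsilon_1.
\]
Subtracting \eqref{HW}, we get $H(Y\mid W,\cC)\ge\chi_t+\epsilon_1$. Finally, $W$ and
$\cC$ determine $[\theta]_v$, and leave $\delta^{-o(1)}$ possibilities for
$[Z_{t+k}]_N$. Hence
\[
\chi_{t+k}=H(Y\mid[Z_{t+k}]_N,[\theta]_v)\ge H(Y\mid W,\cC).\qedhere
\]
\end{proof}

\subsection{Proofs of Proposition \ref{P8} and Theorem \ref{T4}}

\begin{proof}[Proof of Proposition \ref{P8}]
By Lemma \ref{L9} and $\gamma_t\le2$, at least $cN/4$ indices $1\le t\le N$ satisfy
$\gamma_t\ge c/2$. Among them we can find at least $(cN/4-k)/k$ that are at most
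$N-k$ and differ pairwise by at least $k$. Lemmas \ref{L9} and \ref{L11} then give
\[
k-4\ge\chi_N\ge\epsilon_1(cN/4-k)/k.
\]
The numbers $c$, $k$ and $\epsilon_1$ do not depend on $N$, so this is false for
large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Apply Proposition \ref{P8} to countably many choices of $\cA_0$, $\cA$ and $T$.
Part (i) then follows from the Borel--Cantelli lemma and \eqref{holder}.

Let $a$ satisfy (i). Put $K=C_a\times C_b$, $\mu=\mu_a\times\mu_b$ and
$s=d_a+d_b$. Write $V=\ker\pi$, where $\pi(x,y)=\lambda x+y$ and $\lambda\ne0$, and let
$F$ be the continuous density of $\pi\mu$. Suppose that $F(u)>0$. Let $\mu_u$ be a
weak limit point, as $\epsilon\to0$, of the measures
$(2\epsilon)^{-1}\mu|_{\pi^{-1}B(u,\epsilon)}$. It has mass $F(u)$ and is supported on
$K\cap\pi^{-1}(u)$.

Let $R\subset K$ be a product of two cylinders, both of diameter $\asymp r$. Then
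$\mu(R)\asymp r^s$. The measure $\pi(\mu|_R)/\mu(R)$ is a copy, scaled by a factor
$\asymp r$, of one of the measures in (i), with parameter $\asymp\lambda$. So
$\pi(\mu|_R)$ has density $O(r^{s-1})$. Since $R$ is open and closed in $K$, it
follows that $\mu_u(R)=O(r^{s-1})$. The part of $K$ in a ball of radius $r$ is
covered by $O(1)$ such sets. By the mass distribution principle,
$\cH^{s-1}(K\cap\pi^{-1}(u))>0$.

We have $F(\pi z)>0$ for $\mu$-a.e. $z$, which proves positivity in (ii). Since
$\cH^s(K)<\infty$, \cite[Theorem 7.7]{Ma} shows that
$\cH^{s-1}(K\cap\pi^{-1}(u))<\infty$ for Lebesgue-a.e. $u$. This then holds for
$\pi\mu$-a.e. $u$, which completes the proof.
\end{proof}

\end{document}
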